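\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{colorlinks=true,urlcolor=black,linkcolor=black,citecolor=black}

\newcommand{\sub}{\subseteq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The minimal size of a curved Kakeya set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a compact set in $\R^2$ contains a piece of length $\sim1$ of a parabola of every aperture between $1$ and $2$, or a circle of every radius between $1$ and $2$, then its $\delta$-neighbourhood has area $\gtrsim(\log\delta^{-1})^{-2}$. The construction of Yang and Zhong is therefore optimal. More generally, we determine up to constants the $L^p$-$L^q$ norms of the associated maximal operators for all $p,q$. In particular, the $L^3$ norm of Wolff's circular maximal operator is comparable to $(\log\delta^{-1})^{2/3}$. The underlying estimates hold for all $C^2$ cinematic families of curves.
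\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $0<\delta<1/2$, and let $C_\delta(x,a)=\{y\in\R^2:a-\delta\le|y-x|\le a+\delta\}$. The circular maximal function of Kolasa and Wolff \cite{KW} is
\[
\mathcal C_\delta F(a)=\sup_{x\in\R^2}\frac1{|C_\delta(x,a)|}\int_{C_\delta(x,a)}|F|,\qquad a\in[1,2],
\]
and its counterpart for parabolas is
\[
\mathcal P_\delta F(a)=\sup_{(u,v)\in\R^2}\frac1{2\delta}\int_0^1\int_{-\delta}^{\delta}|F(u+x,v+ax^2+y)|\,dy\,dx .
\]
We write $\norm{\cdot}_{p\to q}$ for the operator norm from $L^p(\R^2)$ to $L^q([1,2])$. The critical exponent is $p=3$, where Wolff's theorem \cite{Wolff97} gives
\begin{equation}\label{eqn_Wolff}
\norm{\mathcal C_\delta}_{3\to3}\lesssim_\eps\delta^{-\eps}\qquad\text{for every }\eps>0 .
\end{equation}
Some loss is unavoidable, because a null set can contain a circle of every radius. The purpose of this article is to find its exact order.

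\subsection{Curves of cinematic curvature}
Circles and parabolas both satisfy Sogge's cinematic curvature condition \cite{Sogge}. The estimate \eqref{eqn_Wolff} was extended to smooth families of this kind by Zahl \cite{Zahl1,Zahl2}, and to $C^2$ families by Pramanik, Yang and Zahl \cite{PYZ}. All these results lose a factor $\delta^{-\eps}$. Estimates without any loss were obtained in \cite{KW} in the range $p<8/3$.

\subsection{Upper and lower bounds}
For $K\sub\R^2$, let $K(\delta)=K+\{0\}\times[-\delta,\delta]$ be its vertical $\delta$-thickening. Yang and Zhong removed a factor $(\log\log\delta^{-1})^2$ from a construction in \cite{KW} and obtained the following.

\begin{theorem}[Yang--Zhong \cite{YZ}]\label{thm_YZ}
Some compact set $K\sub\R^2$ contains a piece of length $\sim1$ of a parabola of each aperture $a\in[1,2]$ and satisfies $|K(\delta)|\lesssim(\log\delta^{-1})^{-2}$. Hence $\norm{\mathcal P_\delta}_{p\to q}\gtrsim(\log\delta^{-1})^{2/p}$.
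\end{theorem}

Chen, Yang and Zhong \cite{CYZ} reached the same bound for circles. For spheres in $\R^n$, $n\ge3$, Chen and Yang \cite{CY} recently showed that the optimal volume is $(\log\delta^{-1})^{-1}$. They point out that in the plane no lower bound better than $c_\eps\delta^\eps$, which comes from \eqref{eqn_Wolff}, seems to be known. Our main theorem closes this gap.

\begin{theorem}[Main theorem]\label{thm_main}
For all $p,q\in[1,\infty]$ and $0<\delta<1/2$, both $\norm{\mathcal P_\delta}_{p\to q}$ and $\norm{\mathcal C_\delta}_{p\to q}$ are comparable to
\begin{equation}\label{eqn_answer}
(\log\delta^{-1})^{\frac2p}+\delta^{\frac12-\frac3{2p}}+\delta^{\frac1q-\frac1p},
\end{equation}
with constants depending only on $p,q$. Consequently, suppose that for each $a\in[1,2]$ a compact set $K$ contains a translate of the graph of $ax^2$ over some subinterval of $[0,1]$ of length $\ell$. Then
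\begin{equation}\label{eqn_area}
|K(\delta)|\gtrsim\ell^3(\log\delta^{-1})^{-2}.
\end{equation}
The same holds, with $\ell=1$, if $K$ contains a circle of each radius in $[1,2]$.
\end{theorem}

Thus the sets in \cite{YZ} and \cite{CYZ} are optimal up to a constant at every scale. The theorem also settles both open problems at the end of \cite{YZ}: the $L^3$ norm is $\sim(\log\delta^{-1})^{2/3}$, and there is no loss at all for $8/3\le p<3$.

\subsection{A generalised maximal estimate}
Let $J$ be a compact interval of positive length. Let $\psi(a,x)$ be a $C^3$ function on a neighbourhood of $[1,2]\times J$ such that
\begin{equation}\label{eqn_psi}
\psi_{xx}\ne0\quad\text{and}\quad\psi_{ax}\psi_{xxx}-\psi_{xx}\psi_{axx}\ne0\quad\text{everywhere},
\end{equation}
and put
\[
\mathcal M_\delta F(a)=\sup_{(u,v)\in\R^2}\frac1{2\delta}\int_J\int_{-\delta}^{\delta}|F(u+x,v+\psi(a,x)+y)|\,dy\,dx .
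\]

\begin{theorem}\label{thm_general}
Under \eqref{eqn_psi}, the norm $\norm{\mathcal M_\delta}_{p\to q}$ is comparable to \eqref{eqn_answer} for all $p,q\in[1,\infty]$, with constants depending only on $\psi,J,p,q$.
\end{theorem}

For the curves $\psi=af(x)$ studied in \cite{YZ}, condition \eqref{eqn_psi} says that $f''\ne0$ and $f'f'''\ne(f'')^2$. The second requirement cannot be dropped, since the graphs of $ae^x$ are all translates of one curve (see also \cite{CY}).

The upper bounds come from a statement that needs no translation invariance. For $h\in C^2[0,1]$ let $\norm h=\max_{0\le j\le2}\sup|h^{(j)}|$, and let $B(f,t)$ denote closed balls in this norm. As in \cite{PYZ}, a bounded Borel set $\cF\sub C^2[0,1]$ is \emph{cinematic} if for some $c>0$
\begin{equation}\label{eqn_cinematic}
\max_{0\le j\le2}|(f-g)^{(j)}(x)|\ge c\norm{f-g}\qquad(f,g\in\cF,\ x\in[0,1]).
\end{equation}
For $f\in\cF$ we set $\mathcal A_\delta F(f)=\frac1{2\delta}\int_0^1\int_{-\delta}^\delta|F(x,f(x)+y)|\,dy\,dx$.

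\begin{theorem}\label{thm_abstract}
Let $\mu$ be a Borel measure on a cinematic family $\cF$ with $\mu(B(f,t))\le t$ for all $f\in\cF$ and $t>0$. Then for $0<\delta<1/2$,
\begin{align}
\norm{\mathcal A_\delta F}_{L^3(\mu)}&\lesssim(\log\delta^{-1})^{2/3}\norm F_{L^3(\R^2)},\label{eqn_L3}\\
\norm{\mathcal A_\delta F}_{L^{2p'}(\mu)}&\lesssim\delta^{\frac12-\frac3{2p}}\norm F_{L^p(\R^2)},\qquad2\le p<3.\label{eqn_Lp}
\end{align}
The constants depend only on $c$, $\sup_{f\in\cF}\norm f$ and $p$.
\end{theorem}

\subsection{Outline of the article}
As in \cite{Wolff97,Schlag,PYZ}, we sort pairs of curves by their distance $t$ and by a scale $r$ measuring how nearly tangent they are. Each parameter takes about $\log\delta^{-1}$ values, and \eqref{eqn_L3} allows us to lose only one of these two logarithms. The main task is to sum over $r$ without loss.

Section \ref{sec_cycles} proves a weighted inequality for four-cycles of tangent curves. Its proof adapts the sum of squares argument of Pinchasi--Radoi\v ci\'c \cite{PR} and Marcus--Tardos \cite{MT}, together with the device of Janzer, Janzer, Methuku and Tardos \cite{JJMT} of cutting each list of neighbours into two halves. The idea of applying this branch of combinatorics to maximal functions is due to \cite{PYZ}. In Section \ref{sec_one_scale} we deduce a lossless estimate for each fixed $(t,r)$.

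Section \ref{sec_saving} gains a small power over the exponent $3/2$ in Wolff's tangency bound \cite{Wolff00}, using the growth condition on $\mu$. Gains over $3/2$ are known in other settings: see Maldague--Ortiz \cite{MO} for well-spaced circles, and Chan--Zheng \cite{CZ} for lenses formed by circles or parabolas. We do not use these results. Section \ref{sec_sum} shows that each curve matters at only a few scales $r$, and carries out the summation. The upper bounds are assembled in Section \ref{sec_proofs}, and the matching examples are in the Appendix.

\section{Four-cycles of tangent curves}\label{sec_cycles}

In Sections \ref{sec_cycles}--\ref{sec_sum}, $\cF\sub C^2[0,1]$ is a Borel set whose members have norm at most $2$, and for some $c_0\in(0,1]$,
\begin{equation}\label{eqn_C}
\max_{0\le j\le2}\ \inf_{[0,1]}|(f-g)^{(j)}|\ge c_0\norm{f-g}\qquad(f,g\in\cF).
\end{equation}
Implicit constants may depend on $c_0$. We fix a measure $\mu$ on $\cF$ with $\mu(B(f,t))\le t$ for $f\in\cF$, $t>0$, and a bounded Borel function $\varphi\ge0$. We write
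\[
d\nu=\varphi\,d\mu,\qquad M=\nu(\cF),\qquad\cH(U)=\int_U\varphi^{3/2}d\mu,\qquad\cH=\cH(\cF),
\]
and $e(G)=(\nu\times\nu)(G)$ for $G\sub\cF\times\cF$. By H\"older's inequality,
\begin{equation}\label{eqn_Holder}
\nu(U)^{3/2}\le\mu(U)^{1/2}\cH(U)\le(\diam U)^{1/2}\cH(U).
\end{equation}
In particular, if $\cH\le1$ then $\nu(B(f,t))\le t^{1/3}$ and $M<2$.

\subsection{Sublevel sets and jets}
The first lemma is standard; compare \cite{KW,PYZ}.

\begin{lemma}\label{lem_sublevel}
Let $f,g\in\cF$, $h=f-g$ and $\tau=\norm h>0$. Then $h$ has at most two zeros. For $\delta>0$ put $S=\{|h|\le\delta\}$ and $\sigma(x)=|h'(x)|+\sqrt{\tau\delta}$. If $x,x'\in S$, then $\sigma(x)\sim\sigma(x')$, and $S$ is covered by two intervals of length $O(\delta/\sigma(x))$.
\end{lemma}
\begin{proof}
Take $j$ with $|h^{(j)}|\ge c_0\tau$ on $[0,1]$. The first claim follows from Rolle's theorem. Assume $S\ne\emptyset$. If $j=0$, then $\tau\lesssim\delta$ and $\sigma\sim\sqrt{\tau\delta}\lesssim\delta$. If $j=1$, then $\sigma\sim\tau+\sqrt{\tau\delta}$, and $S$ is an interval of length $\lesssim\min(1,\delta/\tau)$. The claims follow in both cases.

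If $j=2$, Taylor's theorem gives $2\delta\ge\frac12c_0\tau|x-x'|^2-|h'(x')||x-x'|$. Hence $\tau|x-x'|\lesssim\sigma(x')$, and so $\sigma(x)\lesssim\sigma(x')$. Also, $S$ is a union of at most two intervals on which $h$ is monotone. If one of them has length $\ell$, and $x'$ is its endpoint where $|h'|$ is least, then $2\delta\ge|h'(x')|\ell+\frac12c_0\tau\ell^2$. Thus $\ell\lesssim\delta/\sigma(x')$.
\end{proof}

On $X=[0,1]\times\R^2$, with points $z=(x,y,\xi)$, we use the Heisenberg metric
\[
d(z,z')=\max\big(|x-x'|,|\xi-\xi'|,|\omega(z,z')|^{1/2}\big),
\]
where $\omega(z,z')=y'-y-\frac12(\xi+\xi')(x'-x)$. The triangle inequality holds because $|\omega(z,z'')-\omega(z,z')-\omega(z',z'')|\le d(z,z')d(z',z'')$. We write $x_z$ for the first coordinate of $z$, and
\[
j_f(x)=(x,f(x),f'(x)),\qquad d(z,f)=d(z,j_f(x_z)).
\]
Since $|f''|\le2$, we have $d(j_f(x),j_f(x'))\le2|x-x'|$. Therefore
\begin{equation}\label{eqn_triangle}
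\begin{aligned}
d(z',f)&\le d(z,f)+3d(z,z'),\\
d(z,z')&\le d(z,f)+d(z',f)+2|x_z-x_{z'}|.
\end{aligned}
\end{equation}
For $r>0$ let $\Gamma_r=X\cap(r\Z\times r^2\Z\times r\Z)$. For $R\in\Gamma_r$ let
\[
V_r(R)=\{f\in\cF:d(R,f)\le4r\},\qquad I_R=\{x\in[0,1]:|x-x_R|\le r\}.
\]
One may think of $R$ as an $r\times r^2$ rectangle, and of $V_r(R)$ as the curves tangent to it. Only finitely many of the sets $V_r(R)$ are nonempty. The following facts are immediate.
\begin{enumerate}
\item[(G1)] Every $z\in X$ is within distance $r$ of some $R\in\Gamma_r$, and then $V_r(R)$ contains every $f$ with $d(z,f)\le r$.
\item[(G2)] If $f,g\in V_r(R)$ and $h=f-g$, then $|h(x_R)|\le32r^2$, $|h'(x_R)|\le8r$, and $|h|\le42r^2$ on $I_R$.
\item[(G3)] Given $f$ and $x$, there are $O(1)$ points $R\in\Gamma_r$ with $x_R=x$ and $f\in V_r(R)$.
\end{enumerate}

\subsection{Tangency graphs}
We call $\cF$ \emph{bipartite} if it is split into Borel sets $\cW,\cB$ such that $(f-g)''\ge c_0/4$ for $f\in\cW$, $g\in\cB$. Assume this for the rest of the section. The reflection $f\mapsto-f$ exchanges the roles of $\cW$ and $\cB$.

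Fix an integer $N>32$, large in terms of $c_0$. If $f\in\cW$ and $g\in\cB$ both lie in $V_r(R)$, then (G2) and Taylor's theorem give
\begin{equation}\label{eqn_apart}
(f-g)(x)>32r^2\qquad\text{whenever }|x-x_R|\ge Nr.
\end{equation}

\begin{lemma}\label{lem_two}
Let $f\in\cW$ and $g,\tilde g\in\cB$. Suppose that $f,g\in V_r(R)$, $f,\tilde g\in V_r(\tilde R)$ and $|x_R-x_{\tilde R}|\ge Nr$. Then
\begin{enumerate}
\item $g-\tilde g$ is positive at $x_R$ and negative at $x_{\tilde R}$;
\item no $z\in X$ satisfies both $d(z,g)\le4r$ and $d(z,\tilde g)\le4r$.
\end{enumerate}
The same holds with $\cW,\cB$ exchanged and the signs in (1) reversed.
\end{lemma}
\begin{proof}
Part (1) follows from (G2) and \eqref{eqn_apart}. So $g-\tilde g$ has a zero $x$ between $x_R$ and $x_{\tilde R}$. If, say, $x_R<x_{\tilde R}$, then
\[
(\tilde g-g)'(x)=(f-g)'(x)-(f-\tilde g)'(x)\ge\tfrac14c_0(x_{\tilde R}-x_R)-16r\ge(\tfrac14c_0N-16)r.
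\]
If $z$ as in (2) existed, Lemma \ref{lem_sublevel} with $\delta=32r^2$ and $x'=x_z$ would give $|(\tilde g-g)'(x)|\lesssim r$. This is impossible for large $N$.
\end{proof}

Give the point $(ir,jr^2,kr)\in\Gamma_r$ the \emph{colour} $(i,j,k)\bmod N$. If $R\ne\tilde R$ have the same colour and $V_r(R)\cap V_r(\tilde R)\ne\emptyset$, then $x_R\ne x_{\tilde R}$ because $N>32$, and hence $|x_R-x_{\tilde R}|\ge Nr$. With \eqref{eqn_apart}, this gives one more fact.
\begin{enumerate}
\item[(G4)] A pair $f\in\cW$, $g\in\cB$ lies in $V_r(R)$ for at most one $R$ of each colour.
\end{enumerate}

An \emph{$r$-graph} is a Borel set $E\sub\cW\times\cB$ of \emph{edges}, with a Borel choice of a \emph{label} $R(f,g)\in\Gamma_r$ for each edge, such that $f,g\in V_r(R(f,g))$. We denote an edge by either $fg$ or $gf$. The \emph{local degree} of $f\in\cF$ at $R$ is $\nu\{g:fg\in E,\ R(f,g)=R\}$. A \emph{weight} is a bounded Borel function $w\ge0$ on $E$, regarded as a symmetric function on $\cF\times\cF$ that vanishes off the edges. For a weight $w$ we define
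\begin{align*}
D(f)&=\int w(f,g)\,d\nu(g),\\
\kappa(f,\tilde f)&=\int w(f,g)w(\tilde f,g)1_{R(f,g)=R(\tilde f,g)}\,d\nu(g).
\end{align*}
Below, $\norm\cdot_2$ is the norm of $L^2(\nu)$ or $L^2(\nu\times\nu)$. Note that
\begin{equation}\label{eqn_kappa}
\norm\kappa_2^2=\iint w(f,g)\int_{\{\tilde f:R(\tilde f,g)=R(f,g)\}}w(\tilde f,g)\kappa(f,\tilde f)\,d\nu(\tilde f)\,d\nu(f)\,d\nu(g).
\end{equation}

\subsection{The four-cycle inequality}
The next two results hold for any finite measure $\nu$.

\begin{proposition}\label{prop_cycle}
Every weight on an $r$-graph satisfies $\norm D_2^2\lesssim M\norm\kappa_2$.
\end{proposition}
\begin{proof}
We may assume that all labels have one colour. Two edges with a common endpoint then have either the same label, or labels whose first coordinates differ by at least $Nr$.

A \emph{cycle} is a quadruple $(f,\tilde f,g,\tilde g)\in\cW^2\times\cB^2$ such that $fg$, $f\tilde g$, $\tilde f\tilde g$, $\tilde fg$ are edges. Let $x_1,x_2,x_3,x_4$ be the first coordinates of their labels, in this order. Call the cycle \emph{degenerate} if two cyclically consecutive $x_i$ agree. By Lemma \ref{lem_two}(2), $x_1=x_4$ is equivalent to $x_2=x_3$, and $x_1=x_2$ is equivalent to $x_3=x_4$. Hence the integral of $w(f,g)w(f,\tilde g)w(\tilde f,\tilde g)w(\tilde f,g)$ over the degenerate cycles is at most $\norm\kappa_2^2$. Put
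\[
\chi=\sgn(x_1-x_2)\sgn(x_4-x_3),\qquad\chi'=\sgn(x_1-x_4)\sgn(x_2-x_3).
\]

We claim that $\chi=\chi'=1$ is impossible. Otherwise, after swapping $g$ with $\tilde g$ and $f$ with $\tilde f$ if necessary, we have $x_1<x_2<x_3$ and $x_1<x_4<x_3$. Lemma \ref{lem_two}(1) gives the following signs.
\[
\begin{array}{c|cccc}
&x_1&x_2&x_4&x_3\\\hline
g-\tilde g&+&-&+&-\\
f-\tilde f&-&-&+&+
\end{array}
\]
In particular $x_2\ne x_4$. If $x_2<x_4$ then $g-\tilde g$ has three zeros, and if $x_4<x_2$ then $f-\tilde f$ has three zeros. Both contradict Lemma \ref{lem_sublevel}, and the claim follows. So $\chi+\chi'\le0$ for nondegenerate cycles, while $\chi+\chi'\le1$ for degenerate ones.

Write $x_{fg}$ for $x_{R(f,g)}$. For any weight $v\le w$ define, on $\cB^2$ and $\cW^2$ respectively,
\begin{align*}
S_v(g,\tilde g)&=\int v(f,g)v(f,\tilde g)\sgn(x_{fg}-x_{f\tilde g})\,d\nu(f),\\
S'_v(f,\tilde f)&=\int v(f,g)v(\tilde f,g)\sgn(x_{fg}-x_{\tilde fg})\,d\nu(g).
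\end{align*}
Then $\norm{S_v}_2^2+\norm{S'_v}_2^2$ is the integral of $\chi+\chi'$ over all cycles, weighted by the product of the four values of $v$. Therefore
\begin{equation}\label{eqn_S}
\norm{S'_v}_2\le\norm\kappa_2 .
\end{equation}

For $f\in\cW$ with $D(f)>0$, let $m(f)$ be the least median of $x_{fg}$ with respect to $w(f,g)\,d\nu(g)$; otherwise let $m(f)=0$. For $f\in\cW$ and $g,\tilde g\in\cB$ put
\begin{gather*}
w_0(f,g)=w(f,g)1_{x_{fg}\le m(f)},\qquad w_1(f,g)=w(f,g)1_{x_{fg}\ge m(f)},\\
\Pi(g,\tilde g)=\int w_0(f,g)w_1(f,\tilde g)\,d\nu(f).
\end{gather*}
Then $\frac14\int_\cW D^2d\nu\le\iint\Pi\le M\norm\Pi_2$. Now $\norm\Pi_2^2$ is an integral over cycles with $x_1\le x_2$ and $x_4\le x_3$. A nondegenerate cycle of this kind has $\chi=1$, hence $\chi'=-1$. So all of them satisfy $1\le-\chi'+2\cdot1_{\text{degenerate}}$, and \eqref{eqn_S} gives
\[
\norm\Pi_2^2\le-\langle S'_{w_0},S'_{w_1}\rangle+2\norm\kappa_2^2\le3\norm\kappa_2^2 .
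\]
This bounds $\int_\cW D^2d\nu$. The integral over $\cB$ is symmetric.
\end{proof}

\begin{corollary}\label{cor_basic}
\leavevmode
\begin{enumerate}
\item Suppose that an $r$-graph has all local degrees at most $s$. Then the edges with an endpoint in a Borel set $U$ have measure $\lesssim s^{1/2}M\nu(U)^{1/2}$.
\item With $\alpha_R=\nu(\cW\cap V_r(R))$ and $\beta_R=\nu(\cB\cap V_r(R))$, we have
\[
\sum_{R\in\Gamma_r}\min(\alpha_R,\beta_R)\max(\alpha_R,\beta_R)^{1/2}\lesssim M^{3/2}.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Suppose that a weight satisfies $\int w(f,g)^21_{R(f,g)=R}\,d\nu(f)\le1$ for all $g\in\cF$ and $R\in\Gamma_r$. Expand $\kappa$ in \eqref{eqn_kappa} as an integral over $\tilde g$, and apply Cauchy--Schwarz in $\tilde f$. This gives
\[
\norm\kappa_2^2\le\iiint w(f,g)w(f,\tilde g)\,d\nu(g)\,d\nu(\tilde g)\,d\nu(f)=\norm D_2^2.
\]
By Proposition \ref{prop_cycle}, $\norm D_2\lesssim M$, and so $\int_UD\,d\nu\lesssim M\nu(U)^{1/2}$.

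For (1), take $w=s^{-1/2}$. For (2), fix a colour. For each $R$ of that colour with $\alpha_R\beta_R>0$, join all of $\cW\cap V_r(R)$ to all of $\cB\cap V_r(R)$, with label $R$ and weight $\max(\alpha_R,\beta_R)^{-1/2}$. By (G4) no edge is used twice. Now take $U=\cW$ and sum over the colours.
\end{proof}

\section{Estimates at a single scale}\label{sec_one_scale}

In this section $\cF$ need not be bipartite. Fix $\delta>0$ and $\theta\in[1/2,1]$.

\subsection{The cost of a set of pairs}
For a Borel set $G\sub\cF\times\cF$ of ordered pairs, let
\begin{gather*}
n_G(f,x)=\nu\{g:(f,g)\in G,\ |f(x)-g(x)|\le\delta\},\\
\mathcal J(G)=\int_\cF\int_0^1n_G(f,x)^\theta\,dx\,d\nu(f).
\end{gather*}
We say that a Borel set $G'$ \emph{orients} $G$ if it contains $(f,g)$ or $(g,f)$ whenever $(f,g)\in G$. Let $\cost(G)$ be the infimum of $\mathcal J(G')$ over all such $G'$. Since $\theta\le1$, both $\mathcal J$ and $\cost$ are countably subadditive.

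Suppose that $G'$ orients $G$, and that $|f(x)-g(x)|\le\delta$ for all $f,g$ in a set $S\sub\cF$. For $f\in S$ we have $\nu\{g\in S:(f,g)\in G'\}\le\min(\nu(S),n_{G'}(f,x))$. Hence
\begin{equation}\label{eqn_use}
e(G\cap S^2)\le2\nu(S)^{1-\theta}\int_Sn_{G'}(f,x)^\theta\,d\nu(f).
\end{equation}

\subsection{Decomposition by distance}\label{sec_distance}
By \eqref{eqn_C}, the map $f\mapsto(f(0),f'(0),f''(0))$ is bi-Lipschitz from $\cF$ into $\R^3$. For $t>0$, the preimages of a grid of cubes of side $c_0^2t/8$ partition $\cF$ into \emph{cells} of diameter at most $c_0t/8$. Each cell is within distance $t$ of $O(1)$ others. Two cells $\cW,\cB$ form a \emph{$t$-pair} if $t/2<\norm{f-g}\le t$ for some $f\in\cW$, $g\in\cB$. In that case $\diam(\cW\cup\cB)\le2t$. Put
\[
\Sigma_\theta(t)=\int\nu(B(f,t))^\theta\,d\nu(f).
\]
This is comparable to the sum of $\nu(Q)^{1+\theta}$ over the cells $Q$. Using also \eqref{eqn_Holder}, we get
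\begin{equation}\label{eqn_Sigma}
\sum_{t\text{-pairs}}\nu(\cW\cup\cB)^{1+\theta}\lesssim\Sigma_\theta(t),\qquad\Sigma_{1/2}(t)\lesssim t^{1/2}\cH .
\end{equation}

The pairs with $\norm{f-g}\le4\delta/c_0$, which we call \emph{near}, have cost at most $\Sigma_\theta(4\delta/c_0)$. Every other pair lies, up to order, in $\cW\times\cB$ for a $t$-pair with $t$ dyadic and $4\delta/c_0<t\le4$. Fix such a $t$-pair and put $\delta'=\delta/t<1$. By \eqref{eqn_C} and the size of the cells, we can name the two cells so that, for some $j\in\{0,1,2\}$,
\[
(f-g)^{(j)}\ge c_0t/4\quad\text{on }[0,1]\qquad\text{for all }f\in\cW,\ g\in\cB .
\]
We fix such a $j$ and call it the \emph{type} of the $t$-pair. For type $0$ the set $\{|f-g|\le\delta\}$ is empty, and for type $1$ it has measure $O(\delta')$. So H\"older's inequality gives
\begin{equation}\label{eqn_type1}
\cost(\cW\times\cB)\lesssim(\delta/t)^{1/2}\nu(\cW\cup\cB)^{1+\theta}\qquad\text{for types $0$ and $1$.}
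\end{equation}
For type $2$ we \emph{normalise}: we pick $g_0\in\cB$, apply the map $f\mapsto(f-g_0)/t$ to $\cW\cup\cB$, push $\nu$ forward, and replace $\delta$ by $\delta'$. Costs are unchanged, and we obtain a bipartite family with the same $c_0$.

\subsection{Decomposition by tangency}\label{sec_tangency}
Consider a bipartite family $\cW\cup\cB$, with costs taken at thickness $\delta'<1$. Let $r_0=\sqrt{\delta'}$. The \emph{scale} of $(f,g)\in\cW\times\cB$ is the least $r\in\{r_0,2r_0,4r_0,\dots\}$ such that $f,g\in V_r(R)$ for some $R\in\Gamma_r$. It exists and is at most $4$, as one sees by taking $R=0$. We use the first such $R$, in a fixed enumeration, as the label. This partitions $\cW\times\cB$ into $r$-graphs $G_r$.

\begin{lemma}\label{lem_one_scale}
Suppose that $G$ consists of edges of $G_r$ with one label $R$, each taken in either or both orders. Then for every $f$,
\begin{equation}\label{eqn_one_label}
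\int_0^1n_G(f,x)^\theta dx\lesssim(\delta')^\theta r^{1-2\theta}\nu\{g:(f,g)\in G\}^\theta .
\end{equation}
Moreover,
\begin{equation}\label{eqn_one_scale}
\cost(G_r)\lesssim(\delta')^\theta r^{1-2\theta}\nu(\cW\cup\cB)^{1+\theta}.
\end{equation}
\end{lemma}
\begin{proof}
Let $fg$ be an edge of $G_r$ with label $R$, and let $S=\{|f-g|\le\delta'\}$. By \eqref{eqn_apart}, $S$ lies within $Nr$ of $x_R$. We claim that $|S|\lesssim\delta'/r$. For $r=r_0$ this follows from Lemma \ref{lem_sublevel}, since $\norm{f-g}\sim1$. If $r\ge2r_0$ and $x\in S$, then $d(j_g(x),f)>r/2$ by (G1) and the minimality of $r$. As $|(f-g)(x)|^{1/2}\le r/2$, this forces $|(f-g)'(x)|>r/2$, and Lemma \ref{lem_sublevel} applies again.

Thus $n_G(f,\cdot)$ is supported in an interval of length $O(r)$, and its integral is $\lesssim(\delta'/r)\nu\{g:(f,g)\in G\}$. H\"older's inequality gives \eqref{eqn_one_label}.

Now order the edges with label $R$ so that they start in $\cW$ if $\alpha_R\le\beta_R$, and in $\cB$ otherwise. By \eqref{eqn_one_label}, they cost $\lesssim(\delta')^\theta r^{1-2\theta}\min(\alpha_R,\beta_R)\max(\alpha_R,\beta_R)^\theta$. Since $\theta\ge1/2$, Corollary \ref{cor_basic}(2) gives \eqref{eqn_one_scale}.
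\end{proof}

\subsection{Rich points}
Summing these estimates trivially over $t$ and $r$ loses two logarithms. We will need this crude bound in the following form.

\begin{lemma}\label{lem_rich}
Let $\cH\le1$, $0<\rho\le1$ and $0<m\le1/2$. Put $m_P=\nu(V_\rho(P))$ for $P\in\Gamma_\rho$. Then
\[
\sum_{P:\,m_P>m}m_P^{3/2}\lesssim(\log m^{-1})^2 .
\]
\end{lemma}
\begin{proof}
Take $\theta=1/2$ and $\delta=42\rho^2$. Let $G$ be the set of pairs $(f,g)$ that lie in a common $V_\rho(P)$ and satisfy $\norm{f-g}>(m/2)^3$. Apart from near pairs, $G$ is covered by $t$-pairs with $(m/2)^3<t\le4$. This is $O(\log m^{-1})$ values of $t$.

Suppose that $f,g\in V_\rho(P)$ belong to such a $t$-pair of type $2$. After normalisation, (G2) gives $d(j_g(x_P),f)\le\max(r_0,8\rho/t)\lesssim r_0t^{-1/2}$. By (G1), the scale of the pair is $O(r_0t^{-1/2})$. So only $O(\log m^{-1})$ scales occur for each $t$. Now \eqref{eqn_Sigma}, \eqref{eqn_type1} and \eqref{eqn_one_scale} give
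\[
\cost(G)\lesssim\rho(\log m^{-1})^2 .
\]

Let $G'$ orient $G$, and let $m_P>m$. Balls of radius $(m/2)^3$ have $\nu$-measure at most $m/2$, so $e(G\cap V_\rho(P)^2)\ge m_P^2/2$. By (G2) we may apply \eqref{eqn_use} to $S=V_\rho(P)$ at each $x\in I_P$. Integrating in $x$,
\[
\rho\,m_P^{3/2}\le4\int_{V_\rho(P)}\int_{I_P}n_{G'}(f,x)^{1/2}\,dx\,d\nu(f).
\]
By (G3) the sets $V_\rho(P)\times I_P$ have bounded overlap. Summing over $P$ and taking the infimum over $G'$ proves the lemma.
\end{proof}

\section{A power saving for tangencies}\label{sec_saving}

By Corollary \ref{cor_basic}, an $r$-graph with local degrees at most $s$ has measure $O(s^{1/2})$ when $M\lesssim1$. This corresponds to the bound $n^{3/2}$ for tangencies among $n=1/s$ curves. We now improve the exponent, uniformly in $r$.

\begin{proposition}\label{prop_saving}
Let $\cF$ be bipartite with $\cH\le1$, and let $E$ be an $r$-graph with all local degrees at most $s$. Then $e(E)\lesssim s^{\frac12+\frac1{300}}$.
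\end{proposition}

The proof occupies the rest of this section. Since $M<2$, we may assume that $s$ is small. Put
\[
T=s^{-1/8},\qquad\rho=Tr,\qquad\Lambda=\log s^{-1}.
\]
As $T^{-1/32}=s^{1/256}$, it suffices to prove
\begin{equation}\label{eqn_goal}
e(E)\lesssim\Lambda^3T^{-1/32}s^{1/2}.
\end{equation}
We will group the labels at the coarser scale $\rho$ and argue according to the mass of each group.

\subsection{Step 0: reductions}
If $\rho>1$, then by (G3) each curve meets $O(T)$ labels, so $e(E)\lesssim Ts=T^{-3}s^{1/2}$. Assume therefore that $\rho\le1$.

The set $U=\{\varphi>T^{1/2}\}$ has $\nu(U)\le T^{-1/4}$. By Corollary \ref{cor_basic}(1), the edges meeting it have measure $O(T^{-1/8}s^{1/2})$. We may thus replace $\varphi$ by zero on $U$ and assume
\begin{equation}\label{eqn_Frostman}
\nu(B(f,\tau))\le T^{1/2}\tau\qquad(f\in\cF,\ \tau>0).
\end{equation}

Assign to each $R\in\Gamma_r$ a \emph{parent} $P\in\Gamma_\rho$ with $d(R,P)\le\rho$. Then $x_R\in I_P$, and $V_r(R)\sub V_\rho(P)$ by \eqref{eqn_triangle}. Let $E_P$ be the set of edges whose label has parent $P$, and let $m_P=\nu(V_\rho(P))$.

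\subsection{Step 1: parents with large mass}
By (G3) each curve meets $O(T)$ labels with a given parent, so $e(E_P)\lesssim Tsm_P$. Lemma \ref{lem_rich} gives
\[
\sum_{m_P>T^3s}e(E_P)\lesssim Ts\,(T^3s)^{-1/2}\Lambda^2=\Lambda^2T^{-1/2}s^{1/2}.
\]

\subsection{Step 2: parents with small mass}
Let $E'$ be the union of the $E_P$ with $m_P\le T^{1/2}s$, and give it the weight $1$. Let $\tau=\norm{f-\tilde f}>0$. By (G2) and Lemma \ref{lem_sublevel}, the points $x_R$ with $f,\tilde f\in V_r(R)$ lie in two intervals of length $O(r\tau^{-1/2})$. By (G3), these $R$ have $O(1+T^{-1}\tau^{-1/2})$ parents. A parent $P$ contributes at most $m_P$ to $\kappa(f,\tilde f)$, so
\[
\kappa(f,\tilde f)\lesssim T^{1/2}s\big(1+T^{-1}\norm{f-\tilde f}^{-1/2}\big).
\]
The inner integral in \eqref{eqn_kappa} is over a set of measure at most $s$. By \eqref{eqn_Frostman}, the integral of $\norm{f-\tilde f}^{-1/2}$ over such a set is at most
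\[
\int_0^\infty\min(s,T^{1/2}y^{-2})\,dy=2T^{1/4}s^{1/2}.
\]
Cauchy--Schwarz and Proposition \ref{prop_cycle} now give
\[
e(E')^4\lesssim\norm D_2^4\lesssim\norm\kappa_2^2\lesssim e(E')\,T^{1/2}s\,(s+T^{-3/4}s^{1/2})\lesssim e(E')\,T^{-1/4}s^{3/2}.
\]
Thus $e(E')\lesssim T^{-1/12}s^{1/2}$.

\subsection{Step 3: nearly parallel curves}
The remaining parents fall into $O(\Lambda)$ classes
\[
\Gamma'=\{P\in\Gamma_\rho:m<m_P\le2m\},\qquad T^{1/2}s\le m\le T^3s=T^{-5}.
\]
Fix one class. By Lemma \ref{lem_rich},
\begin{equation}\label{eqn_count}
\#\Gamma'\lesssim\Lambda^2m^{-3/2}.
\end{equation}
Put $\lambda=T^{-1/8}$, and $|h|_P=\sup_{I_P}|h'|$ for $P\in\Gamma'$. Call $f\in V_\rho(P)$ \emph{heavy at $P$} if
\[
\nu\{\tilde f\in V_\rho(P):|f-\tilde f|_P\le r\}>\lambda m,
\]
and \emph{light at $P$} otherwise.

Choose a maximal set of curves $f_k\in\cW$ that are heavy at $P$ and satisfy $|f_k-f_l|_P>2r$ for $k\ne l$. The corresponding sets of $\tilde f$ are disjoint, so there are at most $2/\lambda$ curves $f_k$. Suppose that $fg\in E_P$ has label $R$, and that $f\in\cW$ is heavy at $P$. Then $|f-f_k|_P\le2r$ for some $k$, and so $|(f_k-g)'(x_R)|\le10r$. As $(f_k-g)''\ge c_0/4$, this confines $x_R$ to an interval of length $O(r)$ that depends only on $g$ and $k$.

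Hence each $g\in\cB\cap V_\rho(P)$ meets such edges at $O(1/\lambda)$ labels, and these edges have measure $O(ms/\lambda)$. The same holds for heavy curves in $\cB$. Summing over $P\in\Gamma'$ with \eqref{eqn_count}, the edges with a heavy endpoint have total measure
\[
\lesssim\Lambda^2m^{-1/2}s/\lambda\le\Lambda^2T^{-1/8}s^{1/2}.
\]

\subsection{Step 4: the remaining curves}
Let $\cW_P\sub\cW$ and $\cB_P\sub\cB$ consist of the curves that are light at $P$, and let $\alpha_P,\beta_P$ be their measures. Make $\tilde E=\bigcup_{P\in\Gamma'}\cW_P\times\cB_P$ into a $\rho$-graph by labelling each pair with the first $P$ whose product contains it. By (G4), $\sum_P\alpha_P\beta_P\lesssim e(\tilde E)$.

Give $\tilde E$ the weight $1$, and consider the inner integral in \eqref{eqn_kappa} for an edge $fg$ with label $P$. It runs over a subset of $V_\rho(P)$. The curves $\tilde f$ with $|f-\tilde f|_P\le r$ have measure at most $\lambda m$, and for them we use $\kappa(f,\tilde f)\le D(f)$. For any other $\tilde f$, the difference $h=f-\tilde f$ has $|h(x)|\le42\rho^2$ and $|h'(x)|>r$ at some $x\in I_P$. By Lemma \ref{lem_sublevel}, the set $\{|h|\le42\rho^2\}$ is then covered by two intervals of length $O(\rho^2/r)=O(T\rho)$. So $f$ and $\tilde f$ share $O(T)$ labels, and $\kappa(f,\tilde f)\lesssim Tm$. Proposition \ref{prop_cycle} gives
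\[
\norm D_2^4\lesssim\lambda m\norm D_2^2+Tm^2e(\tilde E).
\]
Since $e(\tilde E)\lesssim\norm D_2$ and $T^{1/3}m^{1/6}\le T^{-1/2}$, it follows that
\begin{equation}\label{eqn_coarse}
\sum_{P\in\Gamma'}\alpha_P\beta_P\lesssim\norm D_2\lesssim(\lambda m)^{1/2}+(Tm^2)^{1/3}\lesssim(\lambda m)^{1/2}.
\end{equation}

We return to scale $r$. Apply Corollary \ref{cor_basic}(1) to the restriction of $\nu$ to $\cW_P\cup\cB_P$, taking for $U$ whichever of $\cW_P,\cB_P$ has smaller measure. This gives
\[
e\big(E_P\cap(\cW_P\times\cB_P)\big)\lesssim s^{1/2}(\alpha_P+\beta_P)\min(\alpha_P,\beta_P)^{1/2}\lesssim(sm\,\alpha_P\beta_P)^{1/2}.
\]
By Cauchy--Schwarz, \eqref{eqn_count} and \eqref{eqn_coarse}, the sum over $P\in\Gamma'$ is
\[
\lesssim(sm)^{1/2}\cdot\Lambda m^{-3/4}\cdot(\lambda m)^{1/4}=\Lambda T^{-1/32}s^{1/2}.
\]
Summing Steps 3 and 4 over the $O(\Lambda)$ classes, and adding Steps 0--2, we obtain \eqref{eqn_goal}. This proves Proposition \ref{prop_saving}.\qed

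\section{Summation over the tangency scales}\label{sec_sum}

In this section $\cF=\cW\cup\cB$ is bipartite, $\cH\le1$ and $\theta=1/2$. Costs are taken at thickness $\delta'<1$, and $G_r$ is as in Section \ref{sec_tangency}. We show that all the scales together obey the bound that \eqref{eqn_one_scale} gives for a single scale.

\begin{theorem}\label{thm_bipartite}
We have $\cost(\cW\times\cB)\lesssim(\delta')^{1/2}$.
\end{theorem}

This rests on a version of Proposition \ref{prop_saving} for all scales at once.

\begin{proposition}\label{prop_all_scales}
Let $s>0$. For each $r$, let $E_r\sub G_r$ be a Borel set with all local degrees at most $s$, such that each label $R$ occurring in $E_r$ satisfies $\nu(V_r(R))>s/2$. Then $\sum_re(E_r)\lesssim s^{\frac12+\frac1{1000}}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_bipartite} assuming Proposition \ref{prop_all_scales}]
For $s=2,1,\frac12,\dots$ we define graphs $G_{r,s}$ with local degrees at most $s$, starting from $G_{r,2}=G_r$. Call $(f,R)$ \emph{full} if the local degree of $f$ at $R$ in $G_{r,s}$ exceeds $s/2$. Let $E_{r,s}$ consist of the edges of $G_{r,s}$ having an endpoint $f$ and label $R$ with $(f,R)$ full. Put $G_{r,s/2}=G_{r,s}\setminus E_{r,s}$. The edges that are never removed have all local degrees zero, and so they cost nothing.

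Orient $E_{r,s}$ by taking $(f,g)$ whenever $fg\in E_{r,s}$ and $(f,R(f,g))$ is full. By \eqref{eqn_one_label},
\[
\cost(E_{r,s})\lesssim(\delta's)^{1/2}\sum_R\nu\{f:(f,R)\text{ is full}\}\lesssim(\delta')^{1/2}s^{-1/2}e(E_{r,s}).
\]
For fixed $s$, the graphs $E_{r,s}$ satisfy the hypotheses of Proposition \ref{prop_all_scales}. Hence $\cost(\cW\times\cB)\lesssim(\delta')^{1/2}\sum_ss^{1/1000}\lesssim(\delta')^{1/2}$.
\end{proof}

We now prove Proposition \ref{prop_all_scales}. The $E_r$ are disjoint, so we may assume that $s$ is small. Put $A=s^{-9}$ and $\Lambda=\log s^{-1}$.

\subsection{Step 1: the labels cluster around few points}
For distinct $z,z'\in X$ and $0<\eta\le1/4$, we claim that
\begin{equation}\label{eqn_two_points}
\nu\{f:\max(d(z,f),d(z',f))\le\eta\,d(z,z')\}\lesssim\eta^{1/3}.
\end{equation}
Let $\ell=d(z,z')$. If the set is nonempty, then \eqref{eqn_triangle} gives $|x_z-x_{z'}|\ge\ell/4$, and so $\ell\le4$. The difference $h$ of two of its members satisfies $|h(x_z)|\le2\eta^2\ell^2$ and $|h'(x_z)|,|h'(x_{z'})|\le2\eta\ell$. By the mean value theorem, $|h''|\le16\eta$ somewhere. Thus $\norm h\lesssim\eta$ by \eqref{eqn_C}, and \eqref{eqn_two_points} follows from \eqref{eqn_Holder}.

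List the finitely many pairs $(R,r)$ such that $R$ is a label of $E_r$, in order of nondecreasing $r$. Going through the list, select $(R,r)$ if $d(R,R')>Ar$ for every previously selected $(R',r')$. Let $Z$ be the set of selected points $R$, which we may assume to be nonempty. By construction,
\begin{equation}\label{eqn_net}
\text{every label of $E_r$ is within distance $Ar$ of $Z$.}
\end{equation}
The selected sets $V_r(R)$ have measure greater than $s/2$. By \eqref{eqn_two_points} with $\eta=4/A$, any two of them meet in a set of measure $O(s^3)$. The union of $\lceil8/s\rceil$ of them would have measure at least $4-O(s)>M$. Therefore $\#Z\le8/s$.

\subsection{Step 2: each curve has one centre}
Call $f$ \emph{exceptional} if there are distinct $z,z'\in Z$ with $\max(d(z,f),d(z',f))\le d(z,z')/A$. By \eqref{eqn_two_points}, the exceptional curves have measure $O(s^{-2}s^3)=O(s)$. We delete all edges meeting them, which lowers $\sum_re(E_r)$ by $O(s)$.

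For each $f$, let $z_f$ be the first point of $Z$ minimising $d(z,f)$, and let $d_f=d(z_f,f)$. Suppose that $f$ is an endpoint of a remaining edge of $E_r$, with label $R$. Take $z\in Z$ with $d(z,R)\le Ar$, using \eqref{eqn_net}. By \eqref{eqn_triangle}, $d_f\le d(z,f)\le4Ar$. As $f$ is not exceptional, $d(z,z_f)\le4A^2r$. Hence
\begin{equation}\label{eqn_centre}
d_f\le4Ar,\qquad d(R,z_f)\le5A^2r.
\end{equation}

\subsection{Step 3: each curve has few active scales}
Let $k_f(\ell)$ be the number of $z\in Z$ with $d(z,z_f)\le\ell$. We say that $f$ is \emph{quiet} at scale $r$ if
\[
r>r_0,\qquad d_f\le A^{-3}r,\qquad k_f(A^3r)<2k_f(A^{-3}r).
\]
Let $U_r$ be the set of $f$ that satisfy $d_f\le4Ar$ and are not quiet at scale $r$. For fixed $f$, the inequalities $A^{-3}r<d_f\le4Ar$ hold at $O(\Lambda)$ scales. Since $k_f$ is nondecreasing with values in $[1,8/s]$, telescoping gives
\[
\sum_r\log\frac{k_f(A^3r)}{k_f(A^{-3}r)}\lesssim\log A\cdot\log(8/s)\lesssim\Lambda^2 .
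\]
So each $f$ lies in $O(\Lambda^2)$ of the sets $U_r$, and
\begin{equation}\label{eqn_active}
\sum_r\nu(U_r)\lesssim\Lambda^2 .
\end{equation}

Next, suppose that $g,\tilde g\in\cF$ are both quiet at scale $r$, and that $d(z_g,z_{\tilde g})\le20A^2r$. We claim that
\begin{equation}\label{eqn_quiet}
d(z_g,g)\le r/2\quad\text{and}\quad d(z_g,\tilde g)\le r/2 .
\end{equation}
Indeed, if $d(z_g,z_{\tilde g})>2A^{-3}r$, then the balls of radius $A^{-3}r$ about these two points are disjoint. Both $k_g(A^3r)$ and $k_{\tilde g}(A^3r)$ are then at least $k_g(A^{-3}r)+k_{\tilde g}(A^{-3}r)$, so one of the two curves is not quiet. Thus $d(z_g,z_{\tilde g})\le2A^{-3}r$. By \eqref{eqn_triangle}, $d(z_g,\tilde g)\le7A^{-3}r$, which proves \eqref{eqn_quiet}.

\subsection{End of proof}
Fix $r$. By \eqref{eqn_centre}, each endpoint of an edge $fg\in E_r$ is quiet or lies in $U_r$, and $d(z_f,z_g)\le10A^2r$. There are three cases.

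\emph{Both endpoints are quiet.} By \eqref{eqn_quiet} and (G1), the pair would have scale at most $r/2$. So this case does not occur.

\emph{Exactly one endpoint is quiet.} Fix $f\in U_r$. Any two quiet neighbours $g,\tilde g$ of $f$ satisfy \eqref{eqn_quiet}. By Lemma \ref{lem_two}(2), the labels of $fg$ and $f\tilde g$ have first coordinates within $Nr$ of each other. By (G3) only $O(1)$ labels occur, so the quiet neighbours of $f$ have measure $O(s)$. These edges contribute $O(s\,\nu(U_r))$.

\emph{Both endpoints lie in $U_r$.} These edges have measure $\lesssim s^{\frac12+\frac1{300}}$ by Proposition \ref{prop_saving}. They also have measure $\lesssim s^{1/2}\nu(U_r)^{3/2}$, by Corollary \ref{cor_basic}(1) for the restriction of $\nu$ to $U_r$. The geometric mean of the two bounds, with exponents $\frac13$ and $\frac23$, is $s^{\frac12+\frac1{900}}\nu(U_r)$.

Summing over $r$ with \eqref{eqn_active}, and restoring the edges deleted in Step 2, we obtain
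\[
\sum_re(E_r)\lesssim s+\Lambda^2s^{\frac12+\frac1{900}}\lesssim s^{\frac12+\frac1{1000}}.
\]
This proves Proposition \ref{prop_all_scales}.\qed

\section{Upper bounds for the maximal operators}\label{sec_proofs}

\subsection{Proof of Theorem \ref{thm_abstract}}
Cut $[0,1]$ into equal intervals $I$ of length at most $c/2$, and let $h=f-g$ with $f,g\in\cF$. If $|h|$ or $|h'|$ is at least $c\norm h$ somewhere on $I$, then it is at least $c\norm h/2$ throughout $I$. Otherwise $|h''|\ge c\norm h$ throughout $I$, by \eqref{eqn_cinematic}. Also, restriction to $I$ is bi-Lipschitz on $\cF$. We treat each $I$ separately. After rescaling both axes and multiplying $\mu$ by a constant, we are in the setting of Section \ref{sec_cycles}.

Let $2\le p\le3$, $\theta=p'-1\in[\frac12,1]$ and $q=2p'$. For bounded $\varphi\ge0$ we have $\int\mathcal A_\delta F\,d\nu=\int|F|\Phi$, where
\[
\Phi(x,y)=(2\delta)^{-1}\nu(S_{x,y}),\qquad S_{x,y}=\{f:|f(x)-y|\le\delta\},\qquad x\in[0,1].
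\]
Take costs at thickness $2\delta$. If $G'$ orients $\cF\times\cF$, then \eqref{eqn_use} gives
\[
\nu(S_{x,y})^{1+\theta}\le2\int_{S_{x,y}}n_{G'}(f,x)^\theta\,d\nu(f).
\]
Integrating in $(x,y)$ yields $\norm\Phi_{p'}^{p'}\lesssim\delta^{-\theta}\cost(\cF\times\cF)$. Note that $(\frac12-\theta)/p'=\frac12-\frac3{2p}$. By duality it therefore suffices to prove that, when $\norm\varphi_{L^{q'}(\mu)}=1$,
\begin{equation}\label{eqn_total}
\cost(\cF\times\cF)\lesssim
\begin{cases}
\delta^{1/2}\log\delta^{-1},&\theta=1/2,\\
\delta^{1/2},&1/2<\theta\le1.
\end{cases}
\end{equation}

\emph{The case $\theta=1/2$.} Here $q'=3/2$ and $\cH=1$. The near pairs cost $O(\delta^{1/2})$ by \eqref{eqn_Sigma}. We claim that each $t$-pair in Section \ref{sec_distance} satisfies
\begin{equation}\label{eqn_pair}
\cost(\cW\times\cB)\lesssim\delta^{1/2}\cH(\cW\cup\cB).
\end{equation}
For types $0$ and $1$ this follows from \eqref{eqn_type1} and \eqref{eqn_Holder}. For type $2$, let $\gamma=(\cH(\cW\cup\cB)/t)^{2/3}$, which we may assume to be positive. Equip the normalised family with the push-forward of $\mu/t$ and the density $\varphi/\gamma$. It then satisfies the assumptions of Section \ref{sec_sum}, and $\nu$ has been divided by $t\gamma$. The cost is homogeneous of degree $3/2$ in $\nu$, so Theorem \ref{thm_bipartite} gives $\cost(\cW\times\cB)\lesssim(t\gamma)^{3/2}(\delta/t)^{1/2}$. This is \eqref{eqn_pair}.

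Each cell belongs to $O(1)$ $t$-pairs, and $t$ takes $O(\log\delta^{-1})$ values. Summing \eqref{eqn_pair} gives \eqref{eqn_total}.

\emph{The case $\theta>1/2$.} Now the sum of \eqref{eqn_one_scale} over $r\ge r_0$ is geometric, and it shows that \eqref{eqn_type1} also holds for type $2$. By \eqref{eqn_Sigma},
\[
\cost(\cF\times\cF)\lesssim\delta^{1/2}\int\sum_{t\in2^\Z}t^{-1/2}\nu(B(f,t))^\theta\,d\nu(f).
\]
We bound the sum by Hedberg's method \cite{Hedberg}. Let $\varphi^*(f)=\sup_{t>0}\nu(B(f,t))/t$. The growth condition on $\mu$ and the $5r$-covering lemma show that $\varphi\mapsto\varphi^*$ is bounded on $L^\infty(\mu)$ and of weak type $(1,1)$. Hence it is bounded on $L^{q'}(\mu)$. We have $\nu(B(f,t))\le\min(t\varphi^*(f),t^{1/q})$ and $\frac\theta q-\frac12=-\frac1q$. Splitting the sum at $t=\varphi^*(f)^{-q'}$, we get
\[
\sum_tt^{-1/2}\nu(B(f,t))^\theta\le\sum_t\min\big(t^{\theta-1/2}\varphi^*(f)^\theta,\,t^{-1/q}\big)\lesssim\varphi^*(f)^{q'-1}.
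\]
Finally $\int(\varphi^*)^{q'-1}\varphi\,d\mu\lesssim1$ by H\"older's inequality. This proves \eqref{eqn_total}.\qed

\subsection{Proof of Theorem \ref{thm_general}}
The lower bound is Proposition \ref{prop_lower} below. We prove the upper bound first for $2\le p\le3$ and $q=2p'$.

By \eqref{eqn_psi}, the map $(a,x)\mapsto(\psi_x,\psi_{xx})$ is a local $C^1$ diffeomorphism. So for some $\eps>0$ it is uniformly bi-Lipschitz on all squares of side $4\eps$ that meet $[1,2]\times J$. Cut $[1,2]$ and $J$ into equal intervals of length at most $\eps$, and cut the plane of translations $(u,v)$ into squares of side $\eps$. Fix one piece of each partition. Let $I$ be the sum of the chosen piece of $J$ and the range of $u$, and consider
\[
f_{a,u,v}(x)=\psi(a,x-u)+v,\qquad x\in I.
\]
Let $h$ be the difference of two such functions, whose parameters differ by $(\Delta a,\Delta u,\Delta v)$. At every point of $I$ we have $|\Delta a|+|\Delta u|\lesssim|h'|+|h''|$ and $|\Delta v|\lesssim|h|+|\Delta a|+|\Delta u|$. Also $\norm h_{C^2(I)}\lesssim|\Delta a|+|\Delta u|+|\Delta v|$. After a translation and a dilation in $x$, these functions thus form a cinematic family with uniform constants.

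For any Borel choice of $(u(a),v(a))$, the image $\mu$ of Lebesgue measure under $a\mapsto f_{a,u(a),v(a)}$ satisfies $\mu(B(f,t))\lesssim t$. So Theorem \ref{thm_abstract} bounds the corresponding piece of $\mathcal M_\delta$. Each piece only sees $F$ on a set of bounded diameter, and these sets have bounded overlap. Since $q\ge p$, we may sum the $q$th powers of the estimates. Thus
\[
\norm{\mathcal M_\delta}_{3\to3}\lesssim(\log\delta^{-1})^{2/3},\qquad\norm{\mathcal M_\delta}_{p\to2p'}\lesssim\delta^{\frac12-\frac3{2p}}\quad(2\le p<3).
\]

Trivially $\norm{\mathcal M_\delta}_{1\to\infty}\lesssim\delta^{-1}$ and $\norm{\mathcal M_\delta}_{\infty\to\infty}\lesssim1$. We now linearise and use the Riesz--Thorin theorem. The first trivial bound extends the estimate on the line $q=2p'$ to $1\le p<3$. On that line $\frac12-\frac3{2p}=\frac1q-\frac1p$. Interpolating with the second trivial bound gives $\delta^{\frac1q-\frac1p}$ whenever $q>p$ and $q\ge2p'$, and gives $(\log\delta^{-1})^{2/p}$ when $q=p\ge3$. All remaining cases follow by lowering $q$ with H\"older's inequality.\qed

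\subsection{Proof of Theorem \ref{thm_main}}
We may assume that $\delta$ is small. For $\psi=ax^2$ and $J=[0,1]$ we have $\mathcal M_\delta=\mathcal P_\delta$, and the two expressions in \eqref{eqn_psi} equal $2a$ and $-4a$. For $\psi=\sqrt{a^2-x^2}$ and $J=[-\frac12,\frac12]$ they equal $-a^2/\psi^3$ and $a^3/\psi^6$. The annulus $C_\delta(0,a)$ contains the vertical $\delta$-thickening of this arc, and it is covered by $O(1)$ fixed rotations of the vertical $O(\delta)$-thickening. So Theorem \ref{thm_general} gives \eqref{eqn_answer} for both operators.

If $K$ is as in the theorem, then $\mathcal M_\delta1_{K(\delta)}\ge\ell$ on $[1,2]$ for the relevant $\psi$. The case $p=q=3$ gives $\ell^3\lesssim(\log\delta^{-1})^2|K(\delta)|$, which is \eqref{eqn_area}.\qed

\section{Appendix}
Table \ref{tab} lists the dominant term of \eqref{eqn_answer} in each range, together with the example that attains it.

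\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
Range & $\norm{\mathcal M_\delta}_{p\to q}$ & Example\\\hline
$q>p$, $q\ge2p'$ & $\sim\delta^{\frac1q-\frac1p}$ & one thickened curve\\\hline
$p<3$, $q\le2p'$ & $\sim\delta^{\frac12-\frac3{2p}}$ & a $\delta^{1/2}\times\delta$ parallelogram\\\hline
$p\ge3$, $q\le p$ & $\sim(\log\delta^{-1})^{2/p}$ & a curved Kakeya set\\\hline
\end{tabular}
\medskip
\caption{The order of the norm of $\mathcal M_\delta$}\label{tab}
\end{table}

The first two examples are standard \cite{KW}. The third is the construction of \cite{YZ,CYZ}, written with binary digits in the manner of Keich \cite{Keich}. We include the short proof so that every $\psi$ in Theorem \ref{thm_general} is covered.

\begin{proposition}\label{prop_lower}
If $\psi$ is $C^3$ and $\psi_{xx}\ne0$, then $\norm{\mathcal M_\delta}_{p\to q}$ is bounded below by a constant multiple of \eqref{eqn_answer}.
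\end{proposition}
\begin{proof}
We may assume that $J=[0,1]$ and that $\delta$ is small. Let $C$ be a large constant. If $F$ is the indicator of the $C\delta$-thickening of the graph of $\psi(1,\cdot)$, then $\mathcal M_\delta F\gtrsim1$ on $[1,1+\delta]$. This gives the term $\delta^{\frac1q-\frac1p}$.

Next let $\xi=\psi_x(1,\frac12)$. For $a$ in a fixed neighbourhood of $1$, the function $\psi(a,\cdot)$ has slope $\xi$ at a point near $\frac12$. So the indicator $F$ of $\{|x|\le\delta^{1/2},\ |y-\xi x|\le C\delta\}$ has $\mathcal M_\delta F(a)\gtrsim\delta^{1/2}$ for these $a$. This gives the term $\delta^{\frac12-\frac3{2p}}$.

Finally, choose an integer $n$ such that $\eta=2^{-2n}$ satisfies $\eta^2\sim\delta$. Cut $[1,2]$ into intervals $[a_0,a_0+\eta]$, and fix one. For $j\ge1$ let $x_j=\min(j/n,1)$. Since $\psi_{xx}\ne0$, there are $u_j,v_j=O(1)$ such that
\[
h_j(x)=\psi_a(a_0,x)-u_j\psi_x(a_0,x)+v_j
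\]
has $h_j(x_j)=h_j'(x_j)=0$. Then $|h_j(x)|\lesssim|x-x_j|^2$. For $a=a_0+\eta\sum_j\eps_j2^{-j}$ with $\eps_j\in\{0,1\}$, use the translation $(u,v)=\eta\sum_j\eps_j2^{-j}(u_j,v_j)$. By Taylor's theorem,
\[
\psi(a,x-u)+v=\psi(a_0,x)+\eta\sum_j\eps_j2^{-j}h_j(x)+O(\eta^2).
\]
Given $x\in[0,1]$, take $1\le k\le n$ with $|x-x_k|\le1/n$. The sum over $j\le k$ takes at most $2^k$ values, and the sum over $j>k$ is $O(2^{-k}n^{-2})$. So the slice at $x$ of the union of these $\delta$-thickened curves has length
\[
\lesssim2^k(\eta2^{-k}n^{-2}+\eta^2)\lesssim\eta n^{-2}.
\]
Let $F$ be the indicator of the union over all $a_0$, restricted to $0\le x\le1$. Then $\norm F_p\lesssim n^{-2/p}$, and $\mathcal M_\delta F\ge1/2$ on $[1,2]$ because $|u|\lesssim\eta$. As $n\sim\log\delta^{-1}$, this gives the remaining term.
\end{proof}

\subsection{Open problems}
\begin{enumerate}
\item Any positive gain in Proposition \ref{prop_saving} would have sufficed, and we have not optimised it. What is the best exponent?
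\item Suppose that a compact set contains the graph over $[0,1]$ of a polynomial of degree $k$ with each leading coefficient in $[1,2]$. Must its $\delta$-thickening have area $\gtrsim(\log\delta^{-1})^{-k}$? This is C\'ordoba's bound \cite{Cordoba} for $k=1$, and it follows from Theorem \ref{thm_general} for $k=2$. For $k\ge3$ our argument does not apply, since Proposition \ref{prop_cycle} needs any two curves to meet at most twice.
\end{enumerate}

\end{document}
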